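# Torus knots are Khovanov concordance minima

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth concordance from a torus knot induces an injection on rational Khovanov homology, and on $\mathfrak{gl}_N$ homology for every $N$. The same holds for all $(1,1)$ L-space knots. This proves Lobb's conjecture on homological minima for the concordance classes of these knots.

## 1. Introduction

Ribbon concordances induce injections on Khovanov and Khovanov–Rozansky homology [LZ, Ka]. Arbitrary concordances need not. Lobb [Lo] calls a knot $K$ a *global minimum* for a knot homology if every concordance starting at $K$ induces a split injection. As an algebraic counterpart of the generalized slice-ribbon conjecture, he conjectures that every concordance class contains a global minimum.

Torus knots are global minima for instanton homology (Daemi–Scaduto [DS]), and L-space knots are global minima for knot Floer homology (Zemke [Ze]). For Khovanov homology, the nontrivial cases previously known to me are:

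- the knots $T(2,n)$, due to Imori–Sano–Sato–Taniguchi [ISST], with integer coefficients, and refined by Sano [Sa];
- the knot $T(4,5)$, due to Lobb [Lo], with rational coefficients.

Both proofs use the spectral sequence to instanton homology.

Write $H_N$ and $\overline H_N$ for unreduced and reduced $\mathfrak{gl}_N$ homology over a field of characteristic zero. The case $N=2$ is Khovanov homology. Maps on reduced homology are defined using a movie with a base point.

**Theorem A.** *Let $K$ be a torus knot or, more generally, a $(1,1)$ L-space knot or the mirror of one. For every $N\ge2$, every smooth concordance $K\to K'$ induces injections*
$$H_N(K)\hookrightarrow H_N(K'),\qquad \overline H_N(K)\hookrightarrow\overline H_N(K').$$
*In particular, $K$ is a global minimum for rational Khovanov homology.*

The family includes all 1-bridge braids [GLV].

**Corollary.** *If $K'$ is concordant to such a knot $K$, then the Khovanov homology of $K$ is a bigraded summand of that of $K'$. Likewise, the reduced HOMFLY-PT homology of $K$ is a trigraded summand of that of $K'$.*

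The proof uses no gauge theory and no computation of Khovanov homology. We work at large $N$, where the homology has enough operations to be indecomposable, and then deform down to small $N$. There are two main steps.

**Theorem B.** *For every knot, $\overline H_N$ carries operators $F_k$ $(k\ge2)$ and $\delta_j$ $(0<j<N)$, of homological degrees $-2$ and $1$, which commute with Reidemeister isomorphisms. Every concordance has a pointed movie whose induced map commutes with all of them.*

Let $E_n=\mathbb C[t_2,\dots,t_n]\otimes\Lambda[\theta_1,\dots,\theta_{n-1}]$, with operators $F_k=\partial/\partial t_k$ and $\delta_j=\partial/\partial\theta_j$.

**Theorem C.** *Let $K$ be as in Theorem A. After possibly mirroring $K$, there is an $n$ such that, for all large $N$, there is an injection $\overline H_N(K;\mathbb C)\hookrightarrow E_n$ commuting with $F_2,\dots,F_n$ and $\delta_1,\dots,\delta_{n-1}$.*

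The $F_k$ are versions of the tautological classes of Gorsky–Hogancamp–Mellit [GHM], and our construction follows theirs. Sano [Sa] proved concordance naturality for the counterpart of $F_2$ when $N=2$. For $T(n,n+1)$, Gorsky–Mellit [GM] computed the corresponding operators on HOMFLY-PT homology. The module $E_n$ is a version of the stable homology of Abel–Hogancamp [AH].

We make no claim about positive characteristic, or about Lobb's conjecture for other concordance classes.

## 2. Background

The homologies and cobordism maps are defined over $\mathbb Q$, so it suffices to work over $\mathbb C$.

We use the foam construction [RW, ETW]. Given a monic polynomial $P$ of degree $N$ over a ring $S$, it assigns a complex $C_P(D)$ to each tangle diagram, compatibly with gluing and base change. We need
$$P=z^N\ \text{ over }\mathbb C,\qquad P=z^N+sz^j\ \text{ over }\mathbb C[s]\quad(0<j<N).$$
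The first choice gives $H_N$.

A point $p$ of $D$ gives a dot operator $x_p$ of quantum degree $2$. For a link diagram with base point $*$, the complex $C_P(D)$ is graded free over $S[x_*]/P(x_*)$. The reduced complex is $\overline C_P=C_P/x_*C_P$. Link diagrams are drawn on $S^2$, and pointed movies avoid the base point. We normalize away the dependence on framing and usually suppress quantum shifts.

We use the following known facts.

**(F1) Functoriality.** Reidemeister and Morse moves induce local chain maps. The resulting map on homology depends only on the isotopy class of the cobordism in $S^3\times I$ [ETW, MWW1]. Concordances preserve both gradings, and mirroring dualizes the theory. For $N=2$ one recovers Khovanov's homology and maps, up to mirroring, regrading and signs [BHPW].

**(F2) Rigidity.** The complex of morphisms between the two sides of a Reidemeister move has cohomology only in degree $0$. Indeed, adding a crossing at the boundary is an equivalence, which reduces the claim to crossingless tangles [BN, ETW].

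**(F3) Braids.** Put $R=\mathbb C[x_1,\dots,x_n]$ and $B_i=R\otimes_{R^{s_i}}R$. Write $x_i$ and $x_i'$ for the left and right actions on a bimodule. The Rouquier complex $T_\beta$ of a braid is the tensor product of the complexes
$$T_{\sigma_i}=[B_i\xrightarrow{\mu}R],\qquad T_{\sigma_i^{-1}}=[R\xrightarrow{\Delta}B_i].$$
Here $R$ is in degree $0$, $\mu$ is multiplication, and $\Delta(1)=x_i-x_{i+1}'$. The foam complexes of crossings are the images of these complexes.

There is an additive closure functor $\mathrm{cl}_P$ on Soergel bimodules. It takes $T_\beta$ to $C_P(\widehat\beta)$, and takes both $x_i$ and $x'_i$ to the same dot [QR, RoW, We]. For $N\ge n$ it takes $\mathbf B=R\otimes_{R^{S_n}}R$ to the equivariant cohomology of a partial flag variety [RW]:
$$\mathrm{cl}_P(\mathbf B)=(S\otimes R)\Big/\Big(\text{coefficients of the remainder of }P(z)\text{ modulo }\textstyle\prod_i(z-x_i)\Big).$$

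**(F4) Large $N$.** For a bounded complex $X$ of Soergel bimodules, let $\mathrm{HHH}(X)$ be the homology of its termwise Hochschild cohomology. There is a spectral sequence, natural in $X$, from $\mathrm{HHH}(X)$ to $H(\mathrm{cl}_{z^N}X)$. Its differentials change the quantum degree by at least $2N$ [Ra, We, QRS].

For a knot, $\mathrm{HHH}=\overline{\mathrm{HHH}}\otimes\mathbb C[x_*]\otimes\Lambda[\theta]$, with $\overline{\mathrm{HHH}}$ finite dimensional. For large $N$ one has $\overline H_N\cong\overline{\mathrm{HHH}}$, by a regrading that is injective on any prescribed finite set of tridegrees [Ra].

**(F5) Deformation.** Suppose $P\in\mathbb C[z]$ has distinct roots of multiplicities $N_1,\dots,N_r$. For knots there is an isomorphism $H(C_P(K))\cong\bigoplus_iH_{N_i}(K)$. It intertwines concordance maps, up to a nonzero scalar on each summand ([RoW] and [MWW2, Theorem C]). The space $H_1(K)$ is one-dimensional, and concordances act on it by isomorphisms.

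## 3. Operations that commute with concordances

Define $\delta_j$ to be the Bockstein of
$$0\to\overline C_P/s\xrightarrow{\ s\ }\overline C_P/s^2\to\overline C_P/s\to0,\qquad P=z^N+sz^j.$$
Maps induced by pointed movies, or by chain maps of Soergel bimodules, are defined over $\mathbb C[s]$. They therefore commute with $\delta_j$.

For the rest of this section, $P=z^N$.

### 3.1. Structures

Fix $k\ge2$ and put $f(z)=z^k$. Its divided differences $f[x,y]$ and $f[x,y,z]$ are the complete symmetric polynomials of degrees $k-1$ and $k-2$. Write $\partial g=dg-(-1)^{|g|}gd$.

Let $G$ be a compact oriented 1-manifold, subdivided into edges $e\colon e^-\to e^+$. A *$G$-structure* on a complex consists of:

- commuting chain endomorphisms $x_p$, one for each vertex;
- operators $\xi_e$ of degree $-1$, one for each edge;
- an operator $u$ of degree $-2$.

We require that $\xi_e$ and $u$ commute with all $x_p$, and that
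$$\partial\xi_e=x_{e^+}-x_{e^-},\qquad \partial u=\sum_e f[x_{e^+},x_{e^-}]\,\xi_e. \tag{1}$$
Structures glue under planar composition, by adding the operators $u$.

**Diagrams.** Subdivide a tangle diagram so that each edge passes through a crossing at most once. On edges without a crossing put $\xi_e=0$.

At a crossing, let $\zeta$ be the map opposite to the differential: $\Delta$ for a positive crossing and $\mu$ for a negative one. Then $\partial\zeta=x_1-x_2'=x_1'-x_2$. Put $\xi=-\zeta$ on the edge from $x_1$ to $x_2'$, and $\xi=\zeta$ on the edge from $x_2$ to $x'_1$.

This crossing contributes $(f[x_1',x_2]-f[x_2',x_1])\zeta$ to the sum in (1). The contribution is zero, because the source or target of $\zeta$ is $R$, where $x_i=x_i'$. Hence $u=0$ defines a structure. Its operators $\xi_e$ anticommute and square to zero.

**Erasing a vertex.** Let $e\colon a\to p$ and $e'\colon p\to b$ be distinct edges. We may erase $p$ by setting
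$$\xi_{\rm new}=\xi_e+\xi_{e'},\qquad u_{\rm new}=u-f[x_a,x_p,x_b]\,\xi_e\xi_{e'}. \tag{2}$$
Equation (1) is preserved, since $\partial(\xi_e\xi_{e'})=(x_p-x_a)\xi_{e'}-(x_b-x_p)\xi_e$. This holds for any structure, whether or not the $\xi_e$ anticommute.

Now suppose $G$ is a union of circles, with a base vertex $*$ such that $x_*=0$. Erase all vertices except $*$ and one vertex on each other circle $c$. Since $f'(0)=0$, we get
$$\partial u=\sum_c f'(x_c)\,\xi_c,$$
where the sum is over the unbased circles.

If $G$ is a single circle, then $u$ is a chain map. We define $F_k$ to be the induced map on homology.

In general there is only a secondary operation. For a cycle $z$, write $z\rightsquigarrow y$ if there are chains $z_c$ with
$$dz_c=\xi_cz,\qquad y=\Big[uz-\sum_cf'(x_c)z_c\Big]. \tag{3}$$
For a single circle this says $y=F_k[z]$.

**Lemma 1.** *For the reduced complex of a pointed link diagram, the relation $\rightsquigarrow$ does not depend on the subdivision, the surviving vertices, or the order of erasure.*

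*Proof.* For each component $c$, the Koszul algebra $\mathcal K_c=\mathbb C[x_p]\otimes\Lambda[\xi_e]$ on its vertices and edges acts on the complex. Its cohomology is $\mathbb C[x]\otimes\Lambda[\xi_c]$, which vanishes in degree $-2$.

Two choices contribute elements $\omega,\omega'\in\mathcal K_c^{-2}$ to $u$. They satisfy $\partial(\omega'-\omega)=(g'-g)\xi_c$, where $g$ and $g'$ are the values of $f'$ at the two surviving vertices. Choose $b\in\mathcal K_c^{-1}$ with $\partial b=g'-g$, taking $b=0$ on the based component.

Then $\omega'-\omega-b\xi_c$ is closed, hence exact. So the cycle in (3) changes by a boundary plus
$$b\xi_cz-(\partial b)z_c=-d(bz_c).$$
Redundant vertices on a crossingless arc can be erased first, with no effect. ∎

### 3.2. Naturality

Let $\phi\colon X\to Y$ be a chain map between complexes with $G$-structures. Call $\phi$ *admissible* if its cone has a $G$-structure with diagonal $x_p$ and with
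$$d=\begin{pmatrix}d&\phi\\0&-d\end{pmatrix},\qquad \xi_e=\begin{pmatrix}\xi_e&h_e\\0&-\xi_e\end{pmatrix},\qquad u=\begin{pmatrix}u&t\\0&u\end{pmatrix}.$$
Admissibility is preserved by gluing on a diagram, by linear functors, and by erasing vertices.

**Lemma 2.**

(a) *Suppose the $x_p$ commute with all morphisms of the underlying category, as boundary dots do. If $\mathrm{Hom}(X,Y)$ has no cohomology in negative degrees, then every chain map $X\to Y$ is admissible.*

(b) *If $\phi$ is admissible and $z\rightsquigarrow y$, then $\phi z\rightsquigarrow\phi_*y$.*

*Proof.* (a) With $h_e=0$, the error in the first equation of (1) is a cycle in $\mathrm{Hom}^{-1}(X,Y)$. Choose $h_e$ to cancel it.

With $t=0$, the error in the second equation is strictly upper triangular. Its boundary is $\pm\sum_e(f(x_{e^+})-f(x_{e^-}))$. This is both diagonal and strictly upper triangular, hence zero. The error is thus a cycle in $\mathrm{Hom}^{-2}(X,Y)$, and we choose $t$ to cancel it.

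(b) After erasure, the off-diagonal entries of (1) read
$$\xi_c\phi=\phi\xi_c-dh_c+h_cd,\qquad u\phi=\phi u+dt+td-\sum_cf'(x_c)h_c.$$
Put $z_c'=\phi z_c-h_cz$. Then $dz'_c=\xi_c\phi z$, and
$$u\phi z-\sum_cf'(x_c)z'_c=\phi\Big(uz-\sum_cf'(x_c)z_c\Big)+dtz.\qquad∎$$

**Lemma 3.** *Let $\phi\colon\overline C(D)\to\overline C(D')$ be induced by a Reidemeister move, a birth, or a saddle merging another component into the based one. If $z\rightsquigarrow y$, then $\phi z\rightsquigarrow\phi_*y$.*

*Proof.* For a Reidemeister move, first erase all vertices in the interior of the disc containing the move. Then apply (F2) and Lemma 2.

For a birth, the new component has $\xi_c=0$, and we take $z_c=0$.

Suppose a saddle merges $c$ into the based component. Place vertices at the four corners of the saddle. Erase all other vertices except $*$ and one on each uninvolved component, and call the resulting operator $u_0$. Three relevant edges remain outside the saddle:

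- an edge $a$ from $*$ to the saddle;
- an edge $c$ from the saddle to itself;
- an edge $b$ from the saddle to $*$.

The map $\phi$ commutes with $u_0$, the $\xi$'s and the dots. The four corner dots agree after composition with $\phi$, since they lie on the same sheet. Write $x$ for their common value.

Finishing the erasure with (2) gives, after composition with $\phi$,
$$u_D=u_0-f[0,x,0]\,\xi_a\xi_b,$$
$$u_{D'}=u_0-f[0,x,x]\,\xi_a\xi_c-f[0,x,0]\,(\xi_a+\xi_c)\xi_b.$$
Hence $u_{D'}\phi=\phi(u_D-\lambda\xi_c)$, where
$$\lambda=(k-1)x^{k-2}\xi_a-x^{k-2}\xi_b.$$
In $\lambda$ we take $x$ to be the dot between $a$ and $b$ in $D$. Then $\partial\xi_a=x$ and $\partial\xi_b=-x$, so $\partial\lambda=f'(x)$. Therefore
$$\lambda\xi_cz=\lambda\,dz_c=f'(x)z_c-d(\lambda z_c).$$
So $u_{D'}\phi z$ equals $\phi(u_Dz-f'(x_c)z_c)$ up to a boundary. Using the chains $\phi z_{c'}$ for the remaining components gives (3). ∎

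**Proof of Theorem B.** It remains to treat $F_k$. Lemma 3 gives Reidemeister invariance.

Given a concordance, straighten it near an arc joining its two ends, and use this arc as the base point. In the complement of the arc, put the concordance in the standard normal form: births, then saddles along disjoint bands, then deaths, with isotopies in between.

The surface is connected. So we can order the bands so that the first ones merge the new circles, one at a time, into the based component. At that stage the diagram is a knot. By the Euler characteristic, the number of remaining saddles equals the number of deaths. After ordering these saddles, the rest of the movie, read backwards, also consists of births, isotopies and merges into the based component.

Write the induced map as $\phi_2\phi_1$ accordingly. By Lemma 3, $\phi_1$ preserves $\rightsquigarrow$. Both of its ends are knots, so it commutes with $F_k$.

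For $\phi_2$, pass to the dual complexes and transpose all operators, with Koszul signs. This preserves (1) and admissibility. It also preserves (2) on diagram complexes, because there the $\xi_e$ anticommute. A transposed death commutes with the old operators, and its extra circle has $\xi_c=0$. A transposed splitting saddle commutes with all outside operators and identifies the four corner dots.

These are the only properties used in Lemmas 1 and 3. So the transpose of $\phi_2$ commutes with the transpose of $F_k$. ∎

## 4. Highly twisted torus knots

Fix $n\ge2$ and $r\ge1$. Let $\beta=(\sigma_1\cdots\sigma_{n-1})^{rn+1}$. It has length $\ell=(n-1)(rn+1)$, and its closure is $T(n,rn+1)$.

**Proposition 4.** *For $N\ge n$ there is a map $\overline H_N(T(n,rn+1))\to E_n$ commuting with $F_2,\dots,F_n$ and $\delta_1,\dots,\delta_{n-1}$. It is injective on the sum of the homological degrees below $-\ell+2r$.*

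*Proof.* Let $X$ be $T_\beta$, shifted to start in degree $0$. The shift affects only signs.

*Step 1: $X$ is homotopy equivalent to a complex whose terms in degrees below $2r$ are free $\mathbf B$-modules.*

Sums of shifts of $\mathbf B$ form a two-sided tensor ideal in the category of Soergel bimodules. Shift the minimal complex of the half twist to start in degree $0$. Its degree $0$ term is $\mathbf B$ [EW, §6], so in the quotient by the ideal it lies in degrees $\ge1$.

The braid $\beta$ is a positive braid times $2r$ half twists. In the quotient, $X$ is therefore equivalent to a complex in degrees $\ge2r$. The minimal complex of $X$ stays minimal in the quotient, so its lower terms lie in the ideal.

*Step 2: comparison with a standard complex.*

Let $\pi$ be the permutation of $\beta$, an $n$-cycle, and put $R_\pi=\mathbf B/(x'_{\pi(i)}-x_i)_i$. Each $T_{\sigma_i}$ has cohomology only in its lowest degree, where it is the bimodule $R$ twisted by $s_i$. All its terms are free on each side. Hence $X$ is a coresolution of $R_\pi$ that splits over the left copy of $R$.

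The ring $\mathbf B$ is the quotient of $R\otimes R$ by the regular sequence $\sum_i({x'_i}^{k}-x_i^k)$, $1\le k\le n$. Tate's theorem [Ta, Theorem 4] gives a free $\mathbf B$-resolution of $R_\pi$:
$$\mathcal A=\mathbf B\otimes\Lambda[\xi_1,\dots,\xi_n]\otimes\mathbb C[u_1,\dots,u_n],$$
$$d\xi_i=x'_{\pi(i)}-x_i,\qquad du_k=\sum_if_k[x'_{\pi(i)},x_i]\,\xi_i,$$
where $f_k=z^k$. Put $I=\mathrm{Hom}_{\mathbf B}(\mathcal A,\mathbf B)$. For each $2\le k\le n$, the action of $\mathcal A$ gives $I$ a structure with $u=u_k$.

Since $\mathbf B$ is Frobenius over $R$, we have $\mathrm{Hom}_{\mathbf B}(-,\mathbf B)\cong\mathrm{Hom}_R(-,R)$. Thus $I$ is also an $R$-split coresolution of $R_\pi$. Moreover, finitely generated free $\mathbf B$-modules are injective relative to $R$-split sequences. This has three consequences.

- The identity of $R_\pi$ lifts to a chain map $\iota\colon X\to I$.
- The complex $\mathrm{Hom}(X,I)\simeq\mathrm{Hom}(R_\pi,I)$ has no negative cohomology. After erasing the interior vertices of the braid, $\iota$ is admissible by Lemma 2(a).
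- The cone of $\iota$ is $R$-split exact. By Step 1 we may take its terms to be free in degrees $\le2r-2$. These terms split off successively, so the cone is homotopy equivalent to a complex in degrees $\ge2r-1$.

Close up and reduce at $x_1$. On homology, $\iota$ commutes with the $F_k$ and $\delta_j$, and it is injective in degrees below $2r$.

*Step 3: the reduced closure of $I$ has homology $E_n$.*

Put $\overline R=R/x_1$, and write the remainder of $z^N$ modulo $\prod_i(z-x_i)$ over $\overline R$ as $\sum_{i=1}^{n-1}\rho_iz^i$. The $\rho_i$ are homogeneous of positive degree. They form a regular sequence, since $x_i^N=0$ in their quotient for every $i$.

By (F3), for $P=z^N+sz^j$ with $j<n$, the reduced closure of $\mathbf B$ is
$$Q=\overline R[s]/(\rho_1,\dots,\rho_j+s,\dots,\rho_{n-1}).$$
The reduced closure of $I$ is $\mathrm{Hom}_{\overline R}(\overline{\mathcal A},Q)$, where $\overline{\mathcal A}=\mathcal A\otimes_{\mathbf B}\overline R$.

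Change generators in $\overline{\mathcal A}$ as follows.

- Partial sums of the $\xi_i$ along the cycle $\pi$, starting at $1$, give elements $\eta_2,\dots,\eta_n$ with $d\eta_i=x_i$.
- The total sum $\xi$ satisfies $du_1=\xi$.
- For $k\ge2$, erasure replaces $u_k$ by a cycle $U_k=u_k+(\text{terms quadratic in the }\xi_i)$. This cycle acts as $F_k$.

Thus
$$\overline{\mathcal A}=\mathrm{Kos}(\overline R;x_2,\dots,x_n)\otimes\big(\mathbb C[u_1]\otimes\Lambda[\xi]\big)\otimes\mathbb C[U_2,\dots,U_n].$$
The middle factor is homotopy equivalent to $\mathbb C$. The graded dual of the last factor is $\mathbb C[t_2,\dots,t_n]$, with $U_k$ acting as $\partial/\partial t_k$.

The Koszul factor is self-dual, so it contributes $\mathbb C\otimes^L_{\overline R}Q$, up to a shift. Resolving $Q$ by its own Koszul complex identifies this with
$$\big(\Lambda[\theta_1,\dots,\theta_{n-1}][s],\ s\,\partial/\partial\theta_j\big).$$
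At $s=0$ these identifications do not depend on $j$. Hence the homology is $E_n$, and $\delta_j=\pm\partial/\partial\theta_j$. Rescaling the $\theta_j$ removes the signs. ∎

## 5. Embedding into a highly twisted torus knot

### 5.1. Knots from line segments

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$ be a Heegaard torus of $S^3$, with origin $o$ and collar $\mathbb T\times[0,1]$. Let the circle $\{x=0\}\times0$ bound a meridian disc $D_0$, and let $\{y=0\}\times1$ bound a meridian disc $D_1$.

For $a,b>0$, let $\gamma$ be the segment from $(0,b)$ to $(a,0)$. Assume it misses $\mathbb Z_{>0}^2$. Project $\gamma$ to $\mathbb T$, and lift it to the collar with height increasing from $0$ to $1$. Close it up by a chord of $D_1$, the arc $o\times[0,1]$, and a chord of $D_0$. A chord may degenerate to a point. Call the resulting knot $K(a,b)$.

Let $g(a,b)$ be the number of points of $\mathbb Z_{>0}^2$ below $\gamma$. The knot changes only by isotopy as long as $\gamma$ crosses no point of $\mathbb Z_{>0}^2$. For coprime integers $p,q$,
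$$K(p,q)=T(p,q),\qquad g(p,q)=(p-1)(q-1)/2.$$
These knots are the Coxeter knots of triangular partitions studied in [CGHM].

Nie [Ni, Theorem 1], building on [GLV], proved that every $(1,1)$ L-space knot is a union of three arcs. One is a geodesic in a flat Heegaard torus. The other two lie in meridian discs with geodesic boundary, one on each side. Lift the geodesic to $\mathbb R^2$, translate, and reflect the coordinates. Since $(1,1)$ knots are invertible, this shows that every knot in Theorem A is some $K(a,b)$ or its mirror.

### 5.2. The Hogancamp–Mellit complexes

Let $\mathbf v$ and $\mathbf w$ be binary words with $l$ ones each, and with $m$ and $m'$ zeros respectively. For a braid or complex $Y$ on $l$ strands, define $Z_{\mathbf v,\mathbf w}(Y)$ on $m+m'+l$ strands by stacking three layers. All added crossings are positive.

1. Label the last $m'+l$ strands by $\mathbf w$. Move those labelled $1$ to the far right, keeping their order.
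2. Cross the first $m$ strands over the next $m'$, and put $Y$ on the last $l$.
3. Move the last $l$ strands to the left, keeping their order, so that the last $m+l$ strands spell $\mathbf v$.

Suppose $a/b$ is irrational and $a,b\notin\mathbb Z$. Then $\gamma$ embeds in $\mathbb T\setminus o$. List its points on $\{x=0\}$ by decreasing $y\in(0,1)$, writing $1$ for the initial point and $0$ for the others. This gives a word $\mathbf v$. Similarly, list its points on $\{y=0\}$ by decreasing $x$, writing $1$ for the terminal point, to get $\mathbf w$.

For the appropriate orientation of $S^3$, the knot $K(a,b)$ is the closure of $Z_{\mathbf v,\mathbf w}(1)$. To see this, draw $\mathbb T\setminus o$ as a square with two bands, one passing over the other. Use the diagonal from $(1,1)$ to $(0,0)$ as a cross-section. The bands give layer 2, and the two chords give layers 1 and 3.

We use the following results of Hogancamp–Mellit [HM], which build on Elias–Hogancamp [EH]. There are complexes $\mathbf K_l$ on $l$ strands, with $\mathbf K_1=\mathrm{Cone}(x\colon R\to R)$, such that:

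**(H1)** $\mathrm{HHH}(Z_{\mathbf v,\mathbf w}(\mathbf K_l))$ lies in even homological degrees, for all $\mathbf v$ and $\mathbf w$.

**(H2)** On two strands, with $\mathbf K_1$ on the right strand, there is an exact triangle
$$\mathbf K_1[2]\to\mathbf K_1\otimes T_{\sigma^2}\to\mathbf K_2[2],$$
whose first map has quantum degree $4$. Here $B_1$ is generated in degree $0$.

We make the first map explicit. There is an equivalence
$$T_{\sigma^2}\simeq[B_1\xrightarrow{x_1-x_1'}B_1\xrightarrow{\mu}R].$$
The map $\Delta$ into the leftmost term defines a chain map $\alpha\colon R[2]\to T_{\sigma^2}$. The module $\mathrm{Hom}(R,B_1)$ is generated by $\Delta$. So, for degree reasons, each of the three possible components of the first map in (H2) is a scalar multiple of $\Delta$. Since $\mu\Delta\ne0$, the chain map condition forces that map to be a multiple of $1\otimes\alpha$.

**Proposition 5.** *Suppose $\gamma$ moves upward across one point of $\mathbb Z_{>0}^2$, at a moment when $a/b$ is irrational and $a,b\notin\mathbb Z$. Let $K_-$ and $K_+$ be the knots before and after. For all large $N$ there is an injection*
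$$\overline H_N(K_-)\hookrightarrow\overline H_N(K_+)$$
*of homological degree $-2$ that commutes with all $F_k$ and $\delta_j$.*

*Proof.* On each coordinate circle, one intersection point moves from just below $1$ to just above $0$. So the words change from $(0\mathbf v,0\mathbf w)$ to $(\mathbf v0,\mathbf w0)$, for some $\mathbf v$ and $\mathbf w$. Put $Z=Z_{1\mathbf v,1\mathbf w}$. As in [HM], there are two positive destabilizations.

- The braid $Z_{0\mathbf v,0\mathbf w}(1)$ contains $\sigma_1$ once. Destabilizing on the left gives the positive permutation braid $Z(1)$.
- In $Z_{\mathbf v0,\mathbf w0}(1)$, the last generator $\sigma_i$ occurs only in a factor $\sigma_i\sigma_{i-1}\sigma_i=\sigma_{i-1}\sigma_i\sigma_{i-1}$. Destabilizing on the right gives $Z(\sigma^2)$.

Thus $K_-$ and $K_+$ are the closures of $Z(1)$ and $Z(\sigma^2)$. Put the base point where $\mathbf K_1$ sits.

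The map $\alpha$ induces a map $\overline H_N(K_-)\to\overline H_N(K_+)$ of degree $-2$, which commutes with the $\delta_j$. The complex $\mathrm{Hom}(R[2],T_{\sigma^2})$ is zero in negative degrees. By Lemma 2, the map also commutes with the $F_k$.

It remains to prove injectivity. Positive destabilization preserves homological degree. By (H1), both $\mathrm{HHH}(Z(\mathbf K_1))$ and $\mathrm{HHH}(Z(\mathbf K_2))$ lie in even degrees. The long exact sequence of (H2) then shows that $1\otimes\alpha$ induces an injection
$$\mathrm{HHH}(Z(\mathbf K_1))\hookrightarrow\mathrm{HHH}(Z(\mathbf K_1\otimes T_{\sigma^2})).$$

These spaces have finite dimensions $2\dim\overline{\mathrm{HHH}}(K_\mp)$. For large $N$, both spectral sequences of (F4) therefore collapse. Let $C_\pm$ be the unreduced $\mathfrak{gl}_N$ complexes of $K_\pm$, and put
$$V_\pm=H(\mathrm{Cone}(x_*\colon C_\pm\to C_\pm)).$$
We conclude that $\alpha\colon V_-\to V_+$ is injective, and that $\dim V_\pm=2\dim\overline H_N(K_\pm)$.

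The kernel and cokernel of $x_*$ are both naturally isomorphic to the reduced complex. This gives natural exact sequences
$$\overline H_N(K_\pm)[1]\to V_\pm\to\overline H_N(K_\pm).$$
By the dimension count, the first arrow is injective. Hence $\alpha$ is injective on $\overline H_N(K_-)$. ∎

**Proof of Theorem C.** After mirroring, $K=K(a,b)$ with $a,b$ generic. Put $g=g(a,b)$. Choose integers $n>\max(a,1)$ and $r\ge n+g$ with $rn+1>b$.

Increase $(a,b)$ to $(n,rn+1)$ along a generic path. The segment crosses $(\ell-n+1)/2-g$ lattice points, one at a time. For large $N$, Proposition 5 and Reidemeister invariance give an injection
$$\overline H_N(K)\hookrightarrow\overline H_N(T(n,rn+1))$$
that commutes with the operators. Its homological degree is $-\ell+n-1+2g$.

The knot $K$ is a positive braid closure, so $\overline H_N(K)$ lies in degrees $\le0$. The image therefore lies in degrees at most $-\ell+n-1+2g$, which is less than $-\ell+2r$. Composing with the map of Proposition 4 gives the required injection. ∎

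## 6. Proof of Theorem A

Fix $M\ge2$. It suffices to show that every self-concordance $\Sigma$ of $K$ induces isomorphisms on $H_M$ and $\overline H_M$. Indeed, one then applies this to a concordance $K\to K'$ followed by its reverse. By duality, we may assume that $K$ has the chirality required in Theorem C.

Choose $N>M$ large enough for Theorem C. Represent $\Sigma$ by a movie as in Theorem B. After composing with an isotopy, we may assume the movie starts and ends at the same pointed diagram $D$. Write $\phi$ for the chain map it induces in each theory.

**A single eigenvalue.** Every nonzero subspace of $E_n$ that is closed under all partial derivatives contains $1$. By Theorem C, any two nonzero subspaces of $\overline H_N(K)$ that are closed under the operators therefore intersect nontrivially. By Theorem B, the generalized eigenspaces of $\phi$ are such subspaces. Hence $\phi$ has a single eigenvalue $c$ on $\overline H_N(K)$.

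**Deformation.** Take $P=z^N+sz^M$, with $\deg s=2(N-M)>0$. Then $C_P(D)$ is a bounded complex of finitely generated graded free modules over the positively graded ring
$$A=\mathbb C[s,x_*]/P(x_*).$$
The map $\phi$ is $A$-linear of degree zero.

Pass to the minimal model of this complex. Its reduction modulo $(s,x_*)$ is $\overline H_N(K)$, so some power of $\phi-c$ has entries in $(s,x_*)$. A degree-zero matrix with entries in this ideal is strictly triangular when the basis is ordered by degree. Hence $\phi-c$ is nilpotent on the minimal model.

Now set $s=1$. The polynomial $z^M(z^{N-M}+1)$ has one root of multiplicity $M$ and $N-M$ simple roots. By (F5), $\phi-c$ is nilpotent on
$$H_M(K)\oplus H_1(K)^{\oplus(N-M)}.$$
The map $\phi$ is invertible on each $H_1(K)$ summand, so $c\ne0$. It is therefore invertible on $H_M(K)$.

**Reduced homology.** Take any pointed movie of $\Sigma$. By (F1) and the above, the cone of its unreduced $\mathfrak{gl}_M$ map is acyclic. This cone is a bounded complex of free $\mathbb C[x_*]/x_*^M$-modules, so it is contractible. It remains contractible modulo $x_*$. Thus the map on $\overline H_M(K)$ is also an isomorphism. ∎

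**Proof of the Corollary.** Concordance maps preserve the bigrading, so the case $N=2$ of Theorem A gives the first statement. For the second, take $N$ so large that (F4) identifies $\overline H_N$ with $\overline{\mathrm{HHH}}$ for both knots, by a regrading that is injective on the union of their supports. Then apply Theorem A. ∎
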